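\documentclass[a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\nd}{\mathrm{nd}}
\newcommand{\hyp}{\mathrm{hyp}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ori}{or}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
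\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[On Hilbert's third problem in hyperbolic space]{On Hilbert's third problem\\ in even-dimensional hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sah's Gauss--Bonnet map sends a hyperbolic polytope to the alternating sum of its angles, regarded as a spherical scissors congruence class. We prove that this map is an isomorphism in every even dimension. Consequently, volume and the generalized Dehn invariants (including the one attached to vertices) classify polytopes in even-dimensional hyperbolic space up to scissors congruence. The proof describes two buildings of a Lorentzian vector space as bar constructions over a commutative monoid, and uses commutativity to retract the homology of one onto that of the other. We also deduce that closed hyperbolic manifolds of the same even dimension and the same volume are scissors congruent.
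\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Gauss--Bonnet map and Hilbert's third problem}

A \emph{polytope} in hyperbolic space $\HH^n$ is a finite union of compact $n$-simplices. Two polytopes are \emph{scissors congruent} if one can be cut into finitely many polytopes that isometries reassemble into the other. Let $\cP(\HH^n)$ be the associated scissors congruence group.

Angles are measured in the scissors congruence group $\cS_m=\cP(S^{m-1})$ of spherical polytopes, or equivalently of polyhedral cones in $\R^m$. We set $\cS_0=\Z$, and write $\widetilde\cS_m$ for the quotient of $\cS_m$ by the convex cones that contain a line. If $F$ is a $j$-dimensional face of a convex polytope $P$, the tangent cone of $P$ at a relative interior point of $F$ is an orthogonal product $T_FP=\R^j\times\angle_FP$. The \emph{generalized Dehn invariants} are
\[
D_j(P)=\sum_{\dim F=j}[F]\otimes[\angle_FP]\ \in\ \cP(\HH^j)\otimes\widetilde\cS_{n-j},\qquad 0\le j<n,
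\]
where $\cP(\HH^0)=\Z$. The following is the hyperbolic case of a question of Dupont--Sah \cite[Question 1]{DS}; see also \cite{Sah79,CZ}.

\begin{question}[Generalized Hilbert's third problem]\label{Hilbert}
Are two polytopes in $\HH^n$ with the same volume and the same generalized Dehn invariants scissors congruent?
\end{question}

The answer is classically yes for $n\le2$. Sydler \cite{Syd} and Jessen \cite{Jes} proved the Euclidean analogue in dimensions $3$ and $4$. For $\HH^3$, Dupont--Sah \cite{DS} described the kernel of the Dehn invariant in terms of group homology, and Campbell--Zakharevich \cite{CZ} gave a conditional answer in all dimensions in terms of Cheeger--Chern--Simons classes. The hyperbolic problem is recorded as open in all dimensions above two in the recent paper of Agarwal--Bilas \cite{AB}.

We answer it in every even dimension. Our main theorem concerns the \emph{Gauss--Bonnet map} studied by Sah \cite{Sah81},
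\[
\gamma\colon\cP(\HH^n)\longrightarrow\cP(S^{n-1}),\qquad \gamma(P)=\sum_F(-1)^{\dim F}\,[T_FP].
\]
The sum runs over all nonempty faces of the convex polytope $P$, including $P$ itself. For a triangle, $\gamma$ is the angle sum minus $\pi$.

\begin{theorem}\label{Main}
For every even $n\ge2$, the map $\gamma\colon\cP(\HH^n)\to\cP(S^{n-1})$ is an isomorphism.
\end{theorem}

\begin{theorem}\label{Dehn}
For every even $n$, two polytopes in $\HH^n$ are scissors congruent if and only if they have the same volume and the same invariants $D_0,D_2,\dots,D_{n-2}$.
\end{theorem}

Both statements hold integrally. The substance of Theorem \ref{Main} is injectivity, for which we know of no earlier proof in any dimension $n\ge4$. Surjectivity is easier, and we include it without claiming it as new.

\begin{remark}\label{Scope}
The vertex invariant $D_0$ is one of the hypotheses of Theorem \ref{Dehn}. One can ask whether it may be omitted. By Theorem \ref{Main} and Lemma \ref{Compatible}, volume and the invariants $(\vol\otimes1)D_j$ for even $j\geq 2$ separate $\cP(\HH^n)$ exactly when their spherical counterparts separate $\cP(S^{n-1})$. We do not settle that question, which is open already for $S^3$. Nor do we answer Question \ref{Hilbert} for odd $n$.
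\end{remark}

\subsection{Lorentzian buildings and the proof strategy}

By the Brianchon--Gram identity, the indicator function of a convex polytope is the alternating sum of those of its tangent cones. On a sphere, the tangent cones are again polytopes. This is why the analogue of Theorem \ref{Main} for even-dimensional spheres, due to Sah \cite{Sah79,Sah81}, is elementary. In $\HH^n$ they have infinite volume. The identity only shows that $\gamma(P)$ determines the class of $P$ in the scissors congruence group $\cP^u(\HH^n)$ of possibly \emph{unbounded} polyhedra. Injectivity of $\gamma$ therefore comes down to the following statement.

\begin{lemma}\label{MainLemma}
For even $n\ge2$, the natural map $\cP(\HH^n)\to\cP^u(\HH^n)$ has a left inverse.
\end{lemma}

Parity matters here. An interval in $\HH^1$ is the difference of two congruent rays, and the natural map is zero for all odd $n$ (Corollary \ref{Odd}).

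One step of our argument can be phrased using an idea from the proof of Rognes' connectivity conjecture for fields by Miller--Patzt--Wilson \cite{MPW}. They trade flags for splittings, which turns buildings into bar constructions on commutative monoids under Day convolution. The algebra of those monoids then gives information that is hard to see on the flags. We use this point of view for that step, though none of their theorems.

In the Lorentzian space $V=\R^{1,n}$, orthogonal complements convert nondegenerate flags into splittings. The building of nondegenerate subspaces becomes a two-sided bar construction, and the building of hyperbolic subspaces becomes a one-sided bar construction over the same commutative monoid. Commutativity allows the two sides to be merged. The result is a retraction on top homology,
\[
\pi\colon\St^{\nd}(V)\longrightarrow\St^{\hyp}(V),
\]
which we call \emph{folding}. It assigns a signed sum of compact polytopes to a simplex whose vertices may lie beyond the sphere at infinity.

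A vertex beyond infinity is the normal vector of a half-space of $\HH^n$. We present the group of unbounded polyhedra using simplices in which these half-spaces are \emph{nested} (Theorem \ref{Presentation}). If every vertex of such a simplex lies beyond infinity, the simplex misses $\HH^n$, so we must show that its fold vanishes in $\cP(\HH^n)$. For this we subdivide at the circumcenters of the faces. The pieces come in pairs with opposite signs that differ by a point reflection, and point reflections preserve orientation exactly when $n$ is even (Proposition \ref{Vanishing}).

Several ingredients have earlier sources. The passage from polytopes to flags is due to Dupont \cite{Dup82}. Hopf algebras and bar constructions were brought into scissors congruence by Sah \cite{Sah79} and Cathelineau \cite{Cat}, and buildings of quadratic spaces are central to \cite{CZ}. The formula for $\pi$ is the usual projection of a Hopf module onto its coinvariants, also known as shuffle regularization. Subdividing into isosceles pieces goes back to Gerling, and was used by Sah \cite{Sah86} to prove homological stability.

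\subsection{Manifolds and dimension four}

A closed hyperbolic manifold has a scissors congruence class, namely that of any fundamental polytope.

\begin{corollary}\label{Manifolds}
Two closed hyperbolic manifolds of the same even dimension have scissors congruent fundamental polytopes if and only if they have the same volume.
\end{corollary}

Let $\cP(\overline\HH^n)$ be the scissors congruence group of polytopes that may have ideal vertices.

\begin{corollary}\label{Four}
The group $\cP(\HH^4)$ is a $\Q$-vector space. Two convex polytopes in $\overline\HH^4$ with all vertices ideal have the same class in $\cP(\overline\HH^4)$ if and only if they have the same volume.
\end{corollary}

\subsection{Overview}

Section \ref{SecFoundations} collects classical facts and extends $\gamma$ to unbounded polyhedra. Section \ref{SecComparison} compares polyhedral chains with chains built from nested half-spaces, and derives the presentation. Section \ref{SecBuildings} constructs the folding map and proves the vanishing result. These are combined in Section \ref{SecMain} to prove Lemma \ref{MainLemma} and Theorem \ref{Main}. Section \ref{SecDehn} deduces Theorem \ref{Dehn} and the two corollaries.

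\section{Geometric foundations}\label{SecFoundations}

We first fix notation and state the classical results we need. We then relate unbounded hyperbolic polyhedra to spherical polytopes.

\subsection{Review of scissors congruence}

Let $V=\R^{1,n}$, with a fixed orientation and the form $\langle x,y\rangle=-x_0y_0+x_1y_1+\dots+x_ny_n$. A vector $x$ is \emph{timelike}, \emph{null}, or \emph{spacelike} if $\langle x,x\rangle$ is negative, zero, or positive. It is \emph{future} if $x_0>0$. We identify $\HH^n$ with the future vectors satisfying $\langle x,x\rangle=-1$, and write $G\subset O(V)$ for its isometry group.

A subspace $U\subseteq V$ is \emph{Lorentzian} if it contains a timelike vector. Such a subspace is nondegenerate, $U^\perp$ is positive definite, and $\HH(U)=U\cap\HH^n$ is a hyperbolic space of dimension $\dim U-1$.

\begin{definition}
A \emph{convex polyhedron} in $\HH(U)$ is an intersection of finitely many closed half-spaces. Let $\mathcal F(U)$ be the group of functions $\HH(U)\to\Z$ generated by the indicator functions of convex polyhedra, where functions that agree almost everywhere are identified. Let $\mathcal F_c(U)$ be the subgroup of functions with bounded support. Define the groups of coinvariants
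\[
\cP(\HH^n)=\mathcal F_c(V)_G,\qquad \cP^u(\HH^n)=\mathcal F(V)_G .
\]
Define $\cS_m$ in the same way from polyhedral cones in $\R^m$ and the group $O(m)$.
\end{definition}

The group $\cP(\HH^n)$ is generated by compact simplices, and $\cS_m$ by simplicial cones. Orthogonal product makes $\bigoplus_m\cS_m$ a commutative ring. Let $r\in\cS_1$ be the class of a ray and $\lambda=2r$ the class of a line, so that $\widetilde\cS_m=\cS_m/\lambda\cS_{m-1}$. Let $\alpha\colon\cS_m\to\R$ be the solid angle, normalized by $\alpha(\lambda^m)=1$. It satisfies $\alpha(\lambda y)=\alpha(y)$.

The following facts are classical. For (i), (ii) and (v) see \cite{Sah79,Dup01}, and for (iv) see \cite{AVS}. Statement (iii) is the Euclidean Brianchon--Gram identity, read in the Klein model.

\begin{theorem}\label{Classical}\leavevmode
\begin{enumerate}[(i)]
\item (Zylev.) Polytopes with the same class in $\cP(\HH^n)$ are scissors congruent.
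\item For $n\ge1$, every element of $\cP(\HH^n)$ is divisible by $2$.
\item Let $P$ be a compact convex polytope. For a face $F$, let $P_F$ be the intersection of those facet half-spaces of $P$ whose boundary contains $F$. Then $1_P=\sum_F(-1)^{\dim F}1_{P_F}$.
\item (Poincar\'e.) For even $j\ge2$ we have $\alpha\circ\gamma=\kappa_j\vol$ on $\cP(\HH^j)$, where $\kappa_j=2(-1)^{j/2}/\vol(S^j)$.
\item The map $\alpha\colon\cS_m\to\R$ is an isomorphism for $m=2,3$.
\end{enumerate}
\end{theorem}

We also need Sommerville's relation.

\begin{lemma}\label{Sommerville}
For a simplicial cone $C\subset\R^m$, we have $\sum_F(-1)^{\dim F}[T_FC]=(-1)^m[C]$ in $\cS_m$. In particular, $2\cS_m\subseteq\lambda\cS_{m-1}$ for odd $m$.
\end{lemma}

\begin{proof}
Let $h_1,\dots,h_m$ be the indicator functions of the half-spaces defining $C$. The left side is the class of $\prod_i(h_i-1)$. This function equals $(-1)^m1_{-C}$ almost everywhere, and $-C$ is congruent to $C$. For the second claim, the face $F=0$ contributes $[C]$ and every other term is a multiple of $\lambda$.
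\end{proof}

\subsection{The Gauss--Bonnet map on unbounded polyhedra}

A finite arrangement of hyperplanes cuts $\HH^n$ into relatively open convex cells. Given $f\in\mathcal F(V)$, choose an arrangement such that $f$ is constant on each $n$-cell. The germ of $f$ at a point $x$ defines a class $f_x\in\cS_n$.

If $x$ and $y$ lie in the same cell, translation along the geodesic from $x$ to $y$ preserves each hyperplane containing that cell, and each of its sides. Hence $f_x=f_y$. Writing $f_e$ for the common value on a cell $e$, we put
\[
\gamma(f)=\sum_e(-1)^{\dim e}f_e .
\]
A new hyperplane either leaves a cell alone or replaces it by two cells of the same dimension and one cell of dimension one less. So $\gamma(f)$ is independent of the arrangement, and we obtain a homomorphism $\gamma\colon\cP^u(\HH^n)\to\cS_n$. The same count, applied to open faces, shows that $\gamma(P)=\sum_F(-1)^{\dim F}[T_FP]$ for every $n$-dimensional convex polyhedron $P$.

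In the other direction, fix $o\in\HH^n$ and send a cone $C\subseteq o^\perp$ to the polyhedron $\HH^n\cap(\R o+C)$. This defines a homomorphism $c\colon\cS_n\to\cP^u(\HH^n)$, which does not depend on $o$.

\begin{lemma}\label{Cone}
The composite $c\circ\gamma\colon\cP(\HH^n)\to\cP^u(\HH^n)$ is the natural map. The composite $\gamma\circ c$ is multiplication by $(-1)^n$.
\end{lemma}

\begin{proof}
The first claim is Theorem \ref{Classical}(iii), because $[P_F]=c[T_FP]$. For the second, let $C$ be a simplicial cone. The faces of $\HH^n\cap(\R o+C)$ correspond to the faces of $C$ of the same dimension. Corresponding tangent cones are cut out by the same normal vectors, so they are congruent. Now apply Lemma \ref{Sommerville}.
\end{proof}

\begin{corollary}\label{Odd}
For odd $n$, both $\gamma$ and the natural map to $\cP^u(\HH^n)$ vanish on $\cP(\HH^n)$.
\end{corollary}

\begin{proof}
On $\cP(\HH^n)$ we have $\gamma=\gamma c\gamma=-\gamma$. Theorem \ref{Classical}(ii) gives $\gamma=0$, and hence $c\gamma=0$.
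\end{proof}

\section{Comparison of chain complexes}\label{SecComparison}

The goal of this section is a presentation of $\mathcal F(V)$, Theorem \ref{Presentation}. It holds for either parity of $n$. Throughout the section, $U\subseteq V$ is a Lorentzian subspace of dimension $j+1$.

\subsection{The poset of half-spaces}

\begin{definition}
Let $\cC(U)=\{v\in U:\langle v,v\rangle=1\}$. Order this set by declaring $v<w$ if $w-v$ is future timelike.
\end{definition}

Distinct elements $v,w$ are comparable exactly when $\langle v,w\rangle>1$. Geometrically, the half-spaces $\langle v,\cdot\,\rangle\ge0$ and $\langle w,\cdot\,\rangle\ge0$ are then nested, with boundaries at positive distance. We will use the following consequence repeatedly:
\begin{equation}\label{Spacelike}
\text{a nontrivial nonnegative combination of the elements of a chain is spacelike.}
\end{equation}

Fix $o\in\HH(U)$, let $S^{j-1}$ be the unit sphere of $o^\perp\cap U$, and write $\bar x$ for the projection of $x\in U$ to $o^\perp$. A point of the realization $|\cC(U)|$ determines a convex combination $x$ of the elements of a chain. By \eqref{Spacelike} we have $\bar x\ne0$, so $x\mapsto\bar x/|\bar x|$ defines a map $\beta\colon|\cC(U)|\to S^{j-1}$.

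\begin{lemma}\label{Sphere}
The map $\beta$ is a weak homotopy equivalence.
\end{lemma}

\begin{proof}
For $j=0$ both spaces are empty, so assume $j\ge1$. Let
\[
B_v=\{\omega\in S^{j-1}:\langle v,o+\omega\rangle>0\}.
\]
For spacelike $v$, this is a nonempty open round ball centered at $\bar v/|\bar v|$ that omits the antipode of its center. (It is a point when $j=1$.) In particular it is contractible. A future timelike vector pairs negatively with the future null vector $o+\omega$, so $v<w$ implies $B_w\subseteq B_v$. Let $Z$ be the homotopy colimit of the spaces $B_v$. The projection $p\colon Z\to|\cC(U)|$ is a weak equivalence.

We use the following form of the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lurie}. Suppose a diagram of open subsets of a space $X$ is indexed by a poset, and for each $x\in X$ the subposet indexing the sets that contain $x$ is weakly contractible. Then the homotopy colimit maps to $X$ by a weak equivalence.

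To check the hypothesis, fix $\omega$ and let $w_t=(\sinh t)\,o+(\cosh t)\,\omega\in\cC(U)$. Then $\langle w_t,o+\omega\rangle=e^{-t}$, so $\omega\in B_{w_t}$. If $\omega\in B_v$, then
\[
\langle v,w_t\rangle=\tfrac12e^t\langle v,o+\omega\rangle+O(e^{-t})\longrightarrow\infty .
\]
Hence $v<w_t$ for large $t$. The poset $\{v:\omega\in B_v\}$ is therefore nonempty and directed, so it is weakly contractible. We conclude that the projection $q\colon Z\to S^{j-1}$ is a weak equivalence.

A point of $Z$ determines a pair $(x,\omega)$ with $x$ spacelike and $\omega\in B_x$, and so $\omega\neq-\bar x/|\bar x|$. Thus $\beta p$ and $q$ are never antipodal. They are therefore homotopic, and the lemma follows.
\end{proof}

\subsection{Admissible simplices and polyhedral chains}

\begin{definition}
A tuple of elements of $\HH(U)\cup\cC(U)$ is \emph{admissible} if any two of its entries that lie in $\cC(U)$ are equal or comparable. Entries in $\HH(U)$ are called \emph{finite}. Let $K(U)$ be the chain complex that is free in degree $k$ on the admissible tuples $(x_0,\dots,x_k)$, with the usual alternating boundary. Let $K^\infty(U)$ be the subcomplex of tuples with no finite entry, and let $\overline K(U)=K(U)/K^\infty(U)$.
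\end{definition}

Prepending $o$ contracts the augmented complex of $K(U)$. The subcomplex $K^\infty(U)$ is the ordered chain complex of the simplicial complex $|\cC(U)|$. By Lemma \ref{Sphere}, the homology of $\overline K(U)$ is $\Z$, concentrated in degree $j$. It is generated by $(o,z)$, where the cycle $z$ generates $\widetilde H_{j-1}(K^\infty(U))$.

\begin{definition}
Write $\ori(W)\cong\Z$ for the orientation module of a real vector space $W$. The complex of \emph{polyhedral chains} is
\[
C_k(U)=\bigoplus_{\substack{U'\subseteq U\text{ Lorentzian}\\ \dim U'=k+1}}\mathcal F(U')\otimes\ori(U').
\]
The boundary of an oriented convex polyhedron is the sum of its oriented facets.
\end{definition}

This complex is the filtered colimit of the cellular chain complexes of the finite hyperplane arrangements in $\HH(U)$. Each cell is homeomorphic to a Euclidean space and each skeleton is closed, so each of these complexes computes the Borel--Moore homology of $\HH(U)\cong\R^j$. Hence the homology of $C(U)$ is also $\Z$ in degree $j$, generated by the constant function $1$.

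For a linearly independent admissible tuple $x$, let $\Delta(x)$ be the polyhedron $\HH^n\cap\cone(x)$, oriented by $x$. For a dependent tuple, set $\Delta(x)=0$.

\begin{proposition}\label{Quasi}
The assignment $\Delta$ defines a quasi-isomorphism $\overline K(U)\to C(U)$.
\end{proposition}

\begin{proof}
A nontrivial nonnegative combination of finite entries is timelike. Together with \eqref{Spacelike}, this shows that $0$ is not in the convex hull of an admissible tuple. After positive rescaling, its entries therefore lie in an affine hyperplane that misses $0$. Passing from affine simplices to polyhedral chains commutes with boundaries, and so does restricting to the open set of future timelike vectors. Thus $\Delta$ is a chain map. It vanishes on $K^\infty(U)$ by \eqref{Spacelike}.

The case $j=0$ is clear. For $j\ge1$, the cycle $\Delta(o,z)$ is a constant function, and we evaluate it near $o$. Let $\omega\in S^{j-1}$ be generic and $\epsilon>0$ small. Then $o+\epsilon\omega$ lies in $\cone(o,v_1,\dots,v_j)$ exactly when $\omega$ lies in $\cone(\bar v_1,\dots,\bar v_j)$. Counting with orientations, the constant is the degree of $\beta$ on $z$. This is $\pm1$ by Lemma \ref{Sphere}.
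\end{proof}

\subsection{A presentation of the group of polyhedra}

We now pass to the top quotient of the rank filtration. We use the orientation of $V$ to identify $C_n(V)$ with $\mathcal F(V)$.

\begin{theorem}\label{Presentation}
The group $\mathcal F(V)$ is generated by the elements $\Delta(x)$, where $x$ is an admissible basis of $V$ with at least one finite entry. A complete set of relations is
\[
\sum_{i=0}^{n+1}(-1)^i\Delta(x_0,\dots,\widehat{x_i},\dots,x_{n+1})=0
\]
for admissible $(x_0,\dots,x_{n+1})$, where a term is omitted if it is not a basis or has no finite entry.
\end{theorem}

\begin{proof}
Let $F_d\overline K(U)$ be spanned by the tuples whose span has dimension at most $d+1$, and let $F_dC(U)=C_{\le d}(U)$. The map $\Delta$ respects these filtrations. Let $\gr(U)=\overline K(U)/F_{j-1}\overline K(U)$. Every basis element of $\overline K(U)$ has a finite entry, so its span is Lorentzian. Consequently,
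\[
F_d\overline K(U)/F_{d-1}\overline K(U)=\bigoplus_{\substack{U'\subseteq U\text{ Lorentzian}\\ \dim U'=d+1}}\gr(U').
\]

We claim that $\Delta$ induces a quasi-isomorphism from $\gr(U)$ to $\mathcal F(U)\otimes\ori(U)$, placed in degree $j$. By induction on $j$, it is a quasi-isomorphism on $F_d/F_{d-1}$ for $d<j$, and hence on $F_{j-1}$. Proposition \ref{Quasi} and the five lemma then prove the claim.

Finally, $\gr(V)$ is zero in degrees below $n$. Hence $H_n(\gr(V))$ is the cokernel of the differential $\gr(V)_{n+1}\to\gr(V)_n$, which is the stated presentation.
\end{proof}

\section{Algebraic properties of Lorentzian buildings}\label{SecBuildings}

Here we construct the folding map and evaluate it on chains in $\cC(V)$. We assume $n\ge1$.

\subsection{Steinberg modules}

Let $\St(V)$ be the group of top-dimensional reduced cycles in the Tits building of the vector space $V$. For nonzero vectors $x_0,\dots,x_n$, the \emph{apartment class} is
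\[
[x_0,\dots,x_n]=\sum_{\tau}\sgn(\tau)\big(\spn(x_{\tau(0)})\subset\spn(x_{\tau(0)},x_{\tau(1)})\subset\cdots\big)\in\St(V)
\]
if they form a basis, and $0$ otherwise. Here $\tau$ runs over the permutations of $\{0,\dots,n\}$. The class is alternating, and it is unchanged when an entry is multiplied by a nonzero scalar. For any nonzero vectors $x_0,\dots,x_{n+1}$, we have the standard relation \cite{AR}
\begin{equation}\label{Cocycle}
\sum_{i=0}^{n+1}(-1)^i[x_0,\dots,\widehat{x_i},\dots,x_{n+1}]=0 .
\end{equation}

\begin{definition}
Let $\St^{\nd}(V)\subseteq\St(V)$ consist of the cycles supported on flags of nondegenerate subspaces. Let $\St^{\hyp}(V)\subseteq\St^{\nd}(V)$ consist of those supported on flags of Lorentzian subspaces.
\end{definition}

\begin{example}\label{Admissible}
The apartment class of an admissible basis lies in $\St^{\nd}(V)$. Indeed, a subset that contains a finite entry, or two comparable entries, spans a Lorentzian subspace. Any other nonempty subset spans a spacelike line.
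\end{example}

The link with polytopes is the following theorem; see also \cite{Dup01} and \cite[Section 1]{CZ}.

\begin{theorem}[Dupont \cite{Dup82}]\label{Dupont}
There is an isomorphism of $G$-modules $\St^{\hyp}(V)\cong\mathcal F_c(V)\otimes\ori(V)$ that sends $[p_0,\dots,p_n]$ to $\Delta(p_0,\dots,p_n)$ for all $p_i\in\HH^n$.
\end{theorem}

Let $\theta\colon\St^{\hyp}(V)\to\cP(\HH^n)$ be the resulting map. It satisfies $\theta(gx)=\det(g)\,\theta(x)$ for $g\in G$.

\subsection{Bar constructions and the folding map}

A complete flag of nondegenerate subspaces is the same thing as an ordered orthogonal splitting $(L_0|\cdots|L_n)$ of $V$ into lines, exactly one of which is timelike. The flag is Lorentzian precisely when that line is $L_0$. For $0\le a<n$, let $\partial_a$ be the operation that replaces the two blocks $L_a,L_{a+1}$ by their sum. A combination of splittings lies in $\St^{\nd}(V)$ exactly when every $\partial_a$ kills it.

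These operations are the faces of a bar construction. Consider functors from quadratic spaces and isometric isomorphisms to graded abelian groups, with Day convolution for orthogonal sum. On positive definite spaces, the modules $\ori(W)$, placed in degree $\dim W$, form an augmented graded-commutative monoid $A$. On Lorentzian spaces, they form an $A$-module $M$. After tensoring with $\ori(V)$, the complex of Lorentzian flags is the reduced bar complex for $M\otimes_A^{\mathbb L}\Z$. The complex of nondegenerate flags is the one for $\Z\otimes^{\mathbb L}_AM\otimes^{\mathbb L}_A\Z$. Because $A$ is commutative, its multiplication is a map of monoids, and it induces a map
\[
\Z\otimes^{\mathbb L}_AM\otimes^{\mathbb L}_A\Z\ \simeq\ M\otimes^{\mathbb L}_{A\otimes A}\Z\ \longrightarrow\ M\otimes^{\mathbb L}_A\Z .
\]
We need this map only in top degree. We write it out there and check its properties directly.

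\begin{definition}
Let $s=(L_0|\cdots|L_n)$ be a splitting with $L_i$ timelike. Its \emph{fold} is
\[
\pi(s)=(-1)^i\sum_\tau\sgn(\tau)\,(L_{\tau(0)}|\cdots|L_{\tau(n)}).
\]
The sum is over the permutations with $\tau(0)=i$ for which $(\tau(1),\dots,\tau(n))$ is a shuffle of the sequences $(i-1,\dots,0)$ and $(i+1,\dots,n)$.
\end{definition}

\begin{proposition}\label{Fold}
The fold defines a $G$-equivariant retraction $\pi\colon\St^{\nd}(V)\to\St^{\hyp}(V)$.
\end{proposition}

\begin{proof}
The formula is equivariant, each of its terms begins with the timelike line, and $\pi(s)=s$ when $i=0$. It remains to show that $\pi$ preserves cycles. For each $k$, we will find linear maps $\phi_{k,a}$ such that $\partial_k\pi=\sum_a\phi_{k,a}\partial_a$.

Suppose $k\ge1$. If $\tau(k)$ and $\tau(k+1)$ lie on opposite sides of $i$, exchanging them gives another shuffle of the opposite sign. These terms of $\partial_k\pi(s)$ cancel in pairs. In each remaining term, $\{\tau(k),\tau(k+1)\}=\{a,a+1\}$ for some $a$, and $L_a+L_{a+1}$ is positive definite. For fixed $a$, these terms form a signed sum of reorderings of the blocks of $\partial_as$. The reorderings and signs depend only on $k$, $a$ and $i$, and $i$ can be read off from $\partial_as$. This defines $\phi_{k,a}$ on splittings whose two-dimensional block is positive definite. We define it to be zero on the others.

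Suppose $k=0$. Then $\{\tau(0),\tau(1)\}=\{a,a+1\}$ for some $a$ such that $L_a+L_{a+1}$ is Lorentzian. The rest of $\tau$ is an arbitrary shuffle $\eta$ of $(a-1,\dots,0)$ and $(a+2,\dots,n)$. The coefficient of this term is
\[
(-1)^a\sgn(a,a+1,\eta)\quad\text{if }i=a,\qquad\qquad(-1)^{a+1}\sgn(a+1,a,\eta)\quad\text{if }i=a+1 .
\]
These two signs agree. So for fixed $a$, the sum of these terms again depends only on $\partial_as$. This defines $\phi_{0,a}$ on splittings whose two-dimensional block is Lorentzian, and we define it to be zero on the others.
\end{proof}

\begin{example}
Let $n=1$, $p\in\HH^1$ and $v\in\cC(V)$. Then $\pi[p,v]=[p,q]$, where $q$ is the point of $\HH^1$ orthogonal to $v$. Thus folding truncates at the polar of $v$.
\end{example}

\subsection{Vanishing on chains of half-spaces}

Set $\rho=\theta\circ\pi\colon\St^{\nd}(V)\to\cP(\HH^n)$. Then
\begin{equation}\label{Equivariance}
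\rho(gx)=\det(g)\,\rho(x)\qquad\text{for }g\in G .
\end{equation}
The next result is the only step in the proof of injectivity that depends on the parity of $n$.

\begin{proposition}\label{Vanishing}
Let $n$ be even, and let $v_0,\dots,v_n$ be a basis of $V$ consisting of pairwise comparable elements of $\cC(V)$. Then $\rho[v_0,\dots,v_n]=0$.
\end{proposition}

\begin{proof}
For nonempty $S\subseteq\{0,\dots,n\}$, the subspace $V_S=\spn(v_i:i\in S)$ is nondegenerate by Example \ref{Admissible}. So there is a unique vector $u_S\in V_S$, the \emph{circumcenter}, such that
\[
\langle u_S,v_i\rangle=1\qquad\text{for all }i\in S .
\]
It is nonzero, and $u_{\{i\}}=v_i$.

\emph{Step 1: subdivision.} Let $u$ be a nonzero vector in $\spn(x_0,\dots,x_k)$, and let $y$ be a list of $n-k$ nonzero vectors. Applying \eqref{Cocycle} to $(x_0,\dots,x_k,u,y)$ gives
\[
[x_0,\dots,x_k,y]=\sum_{i=0}^k(-1)^{k-i}[x_0,\dots,\widehat{x_i},\dots,x_k,u,y].
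\]
Use this for $k=n,n-1,\dots,1$, inserting a circumcenter each time. We obtain the identity
\begin{equation}\label{Subdivision}
[v_0,\dots,v_n]=\sum_\tau\sgn(\tau)\,a_\tau,\qquad a_\tau=\big[u_{\{\tau(0)\}},\,u_{\{\tau(0),\tau(1)\}},\,\dots,\,u_{\{0,\dots,n\}}\big],
\end{equation}
in $\St(V)$, where $\tau$ runs over all permutations.

\emph{Step 2: each $a_\tau$ lies in $\St^{\nd}(V)$.} After relabeling, we may take $\tau$ to be the identity. Write $w_k=u_{\{0,\dots,k\}}$. We may assume that $w_0,\dots,w_n$ is a basis, since otherwise $a_\tau=0$. For $k<l$, the difference $w_l-w_k$ is orthogonal to $V_{\{0,\dots,k\}}$. So for $k_1<\dots<k_s$, the vectors
\[
w_{k_1},\quad w_{k_2}-w_{k_1},\quad\dots,\quad w_{k_s}-w_{k_{s-1}}
\]
form an orthogonal basis of $\spn(w_{k_1},\dots,w_{k_s})$. We must show that none of them is null.

For $k\ge1$, the vector $w_k$ is orthogonal to the timelike vector $v_0-v_1$. Hence these vectors and their differences are spacelike. The vector $w_0=v_0$ is spacelike as well. This leaves the vectors $w_k-v_0$ for $k\ge1$. Observe that
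\begin{equation}\label{Radius}
\langle w_k-v_i,w_k-v_i\rangle=\langle w_k,w_k\rangle-1\qquad\text{for all }i\le k .
\end{equation}

For $k=1$, put $b=\langle v_0,v_1\rangle>1$. Then $w_1=(v_0+v_1)/(1+b)$, so $\langle w_1,w_1\rangle=2/(1+b)<1$ and $w_1-v_0$ is timelike.

For $k\ge2$, suppose that $w_k-v_0$ is null. By \eqref{Radius}, the three vectors $v_i-w_k$ with $i=0,1,2$ are all null. Two of them lie in the same closed half of the light cone, so their inner product is at most $0$. Their difference $v_i-v_{i'}$ then satisfies $\langle v_i-v_{i'},v_i-v_{i'}\rangle\ge0$. This contradicts the comparability of $v_i$ and $v_{i'}$.

\emph{Step 3: cancellation.} Pair $\tau$ with the permutation $\tau'$ obtained by exchanging the values $i=\tau(0)$ and $i'=\tau(1)$. The vector $m=v_i-v_{i'}$ is timelike. Let $g$ fix $m$ and act as $-1$ on $m^\perp$. Then $g\in G$ is the reflection in the point $\HH^n\cap\R m$, and $\det(g)=(-1)^n=1$.

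The vector $v_i+v_{i'}$ is orthogonal to $m$, so $gv_i=-v_{i'}$. If $S$ contains both $i$ and $i'$, then $\langle u_S,m\rangle=0$, so $gu_S=-u_S$. Apartment classes ignore the signs of their entries, and therefore $ga_\tau=a_{\tau'}$. By Step 2 and \eqref{Equivariance}, we have $\rho(a_\tau)=\rho(a_{\tau'})$. Since $\tau$ and $\tau'$ have opposite signs, $\rho$ kills the right side of \eqref{Subdivision}.
\end{proof}

\section{The Gauss--Bonnet isomorphism}\label{SecMain}

We can now prove Theorem \ref{Main}. For the rest of the paper, $n\ge2$ is even.

\subsection{Injectivity}

\begin{proof}[Proof of Lemma \ref{MainLemma}]
For a generator $\Delta(x)$ in Theorem \ref{Presentation}, set $R(\Delta(x))=\rho[x]$. This makes sense by Example \ref{Admissible}.

To check the relations, apply $\rho$ to \eqref{Cocycle} for an admissible tuple. Terms that are not bases vanish by definition. Terms with no finite entry vanish by Proposition \ref{Vanishing}. What remains is the relation of Theorem \ref{Presentation}. We thus obtain a homomorphism $R\colon\mathcal F(V)\to\cP(\HH^n)$.

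For $g\in G$, we have $g\Delta(x)=\det(g)\Delta(gx)$ as functions on $\HH^n$. By \eqref{Equivariance}, it follows that $R(g\Delta(x))=R(\Delta(x))$. So $R$ factors through $\cP^u(\HH^n)$.

If every entry of $x$ is finite, then $\pi[x]=[x]$. Theorem \ref{Dupont} then shows that $R(\Delta(x))$ is the class of $\Delta(x)$ in $\cP(\HH^n)$. Compact simplices generate this group, so $R$ is a left inverse to the natural map.
\end{proof}

\subsection{Surjectivity}

\begin{lemma}\label{Image}
The groups $\cP^u(\HH^n)$ and $\cP(\HH^n)$ have the same image under $\gamma$.
\end{lemma}

\begin{proof}
Consider a generator $\Delta(x)$ of $\mathcal F(V)$. Suppose that $x$ has two entries $v<w$ in $\cC(V)$. Let $y$ be the list of the other entries, and let $m\in\HH^n$ be the positive multiple of $w-v$. Then $\cone(v,m,y)$ is the union of $\cone(v,w,y)$ and $\cone(w,m,y)$, which have disjoint interiors. Both $(v,m,y)$ and $(w,m,y)$ are admissible bases with fewer entries in $\cC(V)$. By induction, $\mathcal F(V)$ is generated by compact simplices and by the elements $\Delta(p_1,\dots,p_n,v)$ with all $p_i$ finite and $v\in\cC(V)$.

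For such an element, let $q_i\in\HH(v^\perp)$ be the normalized orthogonal projection of $p_i$. Let $Q\subset\HH(v^\perp)$ be the simplex with vertices $q_i$, and let $E=\HH^n\cap\cone(q_1,\dots,q_n,v)$. The symmetric difference of $E$ and $\HH^n\cap\cone(p_1,\dots,p_n,v)$ lies in the convex hull of the points $p_i$ and $q_i$, so it is bounded. It therefore suffices to show that $\gamma(E)=0$.

Each face $F$ of $Q$ gives two faces of $E$. One is $F$ itself, with tangent cone $T_FQ\times\R_{\ge0}$. The other is the join of $F$ with $v$, which has dimension one more and tangent cone congruent to $T_FQ\times\R$. Hence $\gamma(E)=(r-\lambda)\gamma(Q)$. This vanishes by Corollary \ref{Odd}, because $Q$ is compact and of odd dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Lemma \ref{Cone} and Lemma \ref{MainLemma}, the composite $R\circ c\circ\gamma$ is the identity of $\cP(\HH^n)$. So $\gamma$ is injective. By Lemma \ref{Cone}, $\gamma$ maps $\cP^u(\HH^n)$ onto $\cS_n$. By Lemma \ref{Image}, it also maps $\cP(\HH^n)$ onto $\cS_n$.
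\end{proof}

\section{Dehn invariants and applications}\label{SecDehn}

It remains to express Theorem \ref{Main} in terms of Dehn invariants and to derive its corollaries.

\subsection{Completeness of the Dehn invariants}

For even $j$ with $2\le j\le n$, we have the spherical Dehn invariant \cite{Sah79}
\[
\psi_j\colon\cS_n\longrightarrow\R\otimes\widetilde\cS_{n-j},\qquad\psi_j(C)=\sum_{\dim F=j}\alpha(F)\otimes[\angle_FC].
\]
Here $C$ is a convex polyhedral cone and $F$ runs over its $j$-dimensional faces. In particular, $\psi_n=\alpha$. Let $\psi_0\colon\cS_n\to\widetilde\cS_n$ be the quotient map.

\begin{lemma}\label{Compatible}
On $\cP(\HH^n)$, we have $\psi_0\gamma=D_0$ and $\psi_n\gamma=\kappa_n\vol$. For even $j$ with $0<j<n$, we have $\psi_j\gamma=\kappa_j(\vol\otimes1)D_j$.
\end{lemma}

\begin{proof}
Let $P$ be a convex polytope. The cone $T_EP$ contains a line unless the face $E$ is a vertex, which proves the first claim. The $j$-dimensional faces of $T_EP$ are the cones $T_EF$, for the $j$-dimensional faces $F$ of $P$ containing $E$. The angle of $T_EP$ along $T_EF$ is $\angle_FP$. So for $j\ge2$,
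\[
\psi_j\gamma(P)=\sum_{\dim F=j}\Big(\sum_{E\subseteq F}(-1)^{\dim E}\alpha(T_EF)\Big)\otimes[\angle_FP].
\]
The inner sum equals $\kappa_j\vol(F)$ by Theorem \ref{Classical}(iv).
\end{proof}

The next lemma is a form of a result of Sah \cite[Proposition 6.3.22]{Sah79}. We give the proof to show that torsion causes no difficulty.

\begin{lemma}\label{Separate}
If $x\in\cS_n$ satisfies $\psi_j(x)=0$ for $j=0,2,\dots,n$, then $x=0$.
\end{lemma}

\begin{proof}
For $t\in\Q$, let $e_t\in\cS_2$ be the element with $\alpha(e_t)=t$, given by Theorem \ref{Classical}(v). Thus $e_1=\lambda^2$ and $e_{1/2}=r\lambda$. We prove by induction on $j=2,4,\dots,n$ that
\begin{equation}\label{Layer}
x=e_t\lambda^{j-2}y\qquad\text{for some nonzero }t\in\Q\text{ and some }y\in\cS_{n-j}.
\end{equation}

Since $\psi_0(x)=0$, we can write $x=\lambda z=2rz$ with $z\in\cS_{n-1}$. Lemma \ref{Sommerville} gives $2z=\lambda y$ for some $y$, and so $x=e_{1/2}y$. This is the case $j=2$.

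Assume \eqref{Layer} for some $j$, and let $\bar y$ be the image of $y$ in $\widetilde\cS_{n-j}$. Choose $N\ge1$ with $Nt\in\Z$, so that $Nx=Nt\,\lambda^jy$. By definition, $\psi_j(\lambda^jy)=1\otimes\bar y$. Thus $\psi_j(x)=0$ forces $\bar y$ to have finite order.

If $j<n$, some nonzero multiple of $y$ lies in $\lambda\cS_{n-j-1}$. Lemma \ref{Sommerville} then gives $ky=\lambda^2y'$ for some $k\ge1$ and $y'\in\cS_{n-j-2}$. As $e_t=ke_{t/k}$, we get $x=e_{t/k}\lambda^jy'$, which is \eqref{Layer} for $j+2$. If $j=n$, then $y$ is an element of finite order in $\Z$, and so $x=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Dehn}]
Scissors congruent polytopes have the same invariants. Conversely, suppose that the invariants of $P$ and $Q$ agree. Lemmas \ref{Compatible} and \ref{Separate} give $\gamma(P)=\gamma(Q)$. Theorem \ref{Main} gives $[P]=[Q]$, and Theorem \ref{Classical}(i) finishes the proof.
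\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{Manifolds}]
Triangulate a closed hyperbolic $n$-manifold $M$ by geodesic simplices. The class $[M]\in\cP(\HH^n)$ is the sum of the $n$-simplices. Along any simplex of the triangulation, the tangent cones of the adjacent $n$-simplices tile the tangent space. Hence $\gamma[M]=\chi(M)\lambda^n$. Applying $\alpha$ gives $\chi(M)=\kappa_n\vol(M)$, so the volume determines $\gamma[M]$. Now apply Theorem \ref{Main} and Theorem \ref{Classical}(i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{Four}]
The group $\cP(S^3)$ is a $\Q$-vector space \cite{BBD,Dup01}, so the first claim follows from Theorem \ref{Main}.

For the second, Dupont--Sah \cite{DS} proved that $\cP(\HH^n)\to\cP(\overline\HH^n)$ is an isomorphism for $n\ge2$. The map $\gamma$ extends to $\cP(\overline\HH^4)$ through $\cP^u(\HH^4)$. It is therefore injective on $\cP(\overline\HH^4)$, and satisfies $\alpha\gamma=\kappa_4\vol$ there. A convex polytope with only ideal vertices has no $0$-dimensional face in $\HH^4$, so its image under $\gamma$ lies in $\lambda\cS_3$. By Theorem \ref{Classical}(v), $\alpha$ is injective on $\lambda\cS_3$. Hence the class of such a polytope is determined by its volume.
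\end{proof}

\end{document}
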